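\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm,geometry,enumerate,thm-restate}

\title{Graphs with geometric property (T) that satisfy\\ the coarse Baum--Connes conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Ccs}{\mathbb C_{\mathrm{cs}}}
\newcommand{\Cred}{C^*_{\mathrm{red}}}
\newcommand{\Cmax}{C^*_{\max}}
\newcommand{\Tel}{\mathcal T}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\maketitle

\begin{abstract}
We construct a sequence of finite graphs with geometric property (T) for which the coarse assembly map and the maximal coarse assembly map are both isomorphisms.
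In particular, an expander need not be a counterexample to the coarse Baum--Connes conjecture.
More generally, every sequence of finite connected graphs of bounded degree is a deformation retract of one with geometric property (T), so this property puts no restriction on either assembly map.
\end{abstract}

\section{Introduction}

Throughout, a \emph{graph sequence} is a sequence $X=(X_n)_{n\geq1}$ of non-empty finite connected simple graphs whose vertex degrees have a common bound.
We write $x\sim y$ for adjacency, $d(x,y)$ for the path distance, and $L^2X$ for the space of square-summable functions on the disjoint union of the vertex sets.
The \emph{Laplacian} acts on $L^2X$ by
\[(\Delta_X\xi)(x)=\sum_{y\sim x}(\xi(x)-\xi(y)).\]
We call $X$ an \emph{expander} if $|V(X_n)|\to\infty$ and $0$ is isolated in the spectrum of $\Delta_X$.

An operator $T$ on $L^2X$ has \emph{propagation} at most $R$ if $T_{xy}=0$ unless $x$ and $y$ lie in the same $X_n$ and $d(x,y)\leq R$.
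The bounded operators of finite propagation form a $*$-algebra $\Ccs[X]$.
Because of the degree bound, it contains every matrix with bounded entries and finite propagation.
A \emph{representation} of $\Ccs[X]$ is a unital $*$-homomorphism $\pi$ into the bounded operators on a Hilbert space.
The supremum $\norm T_{\max}$ of $\norm{\pi(T)}$ over all representations is finite \cite{GWY}.

\begin{definition}[\cite{WY2}]
A graph sequence $X$ with $|V(X_n)|\to\infty$ has \emph{geometric property (T)} if, for some $\gamma>0$, the spectrum of $\pi(\Delta_X)$ lies in $\{0\}\cup[\gamma,\infty)$ for every representation $\pi$ of $\Ccs[X]$.
\end{definition}

Such a sequence is an expander.
The basic examples are box spaces of infinite groups with Kazhdan's property (T) \cite{WY3}, and more are given in \cite{AD}.
Winkel \cite{Win} proved that graphs with geometric property (T) have linearly many independent short cycles, and that the property survives small changes that preserve expansion.
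Here we return to the problem for which the property was introduced, which comes from $K$-theory.

Make the disjoint union of the $X_n$ into a metric space, also called $X$, by putting
\begin{equation}\label{eq-metric}
d(x,x')=n+n'+\diam X_n+\diam X_{n'}\qquad(x\in X_n,\ x'\in X_{n'},\ n\neq n').
\end{equation}
Any other choice in which the graphs move apart is coarsely equivalent to this one.
Let $H$ be a separable infinite-dimensional Hilbert space.
Let $\mathbb C[X]$ be the $*$-algebra of bounded operators on $L^2X\otimes H$ that have compact matrix entries and finite propagation for this metric.
Its completion in the operator norm is the \emph{Roe algebra} $\Cred(X)$, and its completion in the largest $C^*$-norm is the \emph{maximal Roe algebra} $\Cmax(X)$ \cite{GWY}.
Note that these are the non-uniform algebras.

The Rips complex $P_R(X)$ has a simplex for each non-empty subset of diameter at most $R$, and the \emph{coarse $K$-homology} of $X$ is $KX_*(X)=\varinjlim_RK_*(P_R(X))$.
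There are \emph{assembly maps}
\[\mu\colon KX_*(X)\to K_*(\Cred(X)),\qquad \mu_{\max}\colon KX_*(X)\to K_*(\Cmax(X)).\]
They are natural for inclusions of subspaces, and $\mu$ is $\mu_{\max}$ followed by the map induced by $\Cmax(X)\to\Cred(X)$ \cite{GWY,WY4}.
The \emph{coarse Baum--Connes conjecture} for $X$ says that $\mu$ is an isomorphism, and its \emph{maximal version} says the same of $\mu_{\max}$.

Yu proved the conjecture for spaces of bounded geometry that embed coarsely in Hilbert space \cite{Yu}.
Expanders do not embed, and certain expanders gave the first counterexamples of bounded geometry \cite{Hig,HLS}.
The class that is missed by $\mu$ is that of the \emph{Kazhdan projection}, the projection onto $\ker\Delta_X$ tensored with a rank one projection on $H$.
Willett and Yu showed that it is missed for every expander of large girth \cite{WY1}.
On the other hand, $\mu_{\max}$ is an isomorphism for these and many other expanders \cite{OY,WY2,CWY}.
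Geometric property (T) was introduced in \cite{WY2} as an obstruction to the maximal conjecture: it makes the Kazhdan projection exist in $\Cmax(X)$ as well.

The trace arguments which show that this projection is missed use suitable covering spaces of the graphs.
So two basic questions remain.
Is every expander a counterexample to the coarse Baum--Connes conjecture?
Is every sequence with geometric property (T) a counterexample to the maximal version?
To our knowledge, no expander was known to satisfy the conjecture, and no sequence with geometric property (T) was known to satisfy either version.
(The relative expanders for which the conjecture is proved in \cite{DWY} contain no expanders.)
Our first theorem answers both questions in the negative.

\begin{restatable}{theorem}{mainthm}\label{thm-main}
There is a graph sequence $\Tel$ with geometric property (T) for which $\mu$ and $\mu_{\max}$ are both isomorphisms.
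\end{restatable}

In particular, the map $\Cmax(\Tel)\to\Cred(\Tel)$ is an isomorphism on $K$-theory.
The analogous statement fails for every infinite group with property (T).
The map itself is not injective, because injectivity is equivalent to property A \cite{FLZ}; see \cite{DT} for the uniform algebras.

One may still ask whether geometric property (T) has any consequence at all for the assembly maps.
To answer this we use two ways of comparing graph sequences.

\begin{definition}\label{def-deform}
Let $X$ and $Y$ be graph sequences such that $Y_n$ is an induced subgraph of $X_n$.
We say that $X$ \emph{deforms onto} $Y$ if there are a map $f$, sending each $V(X_n)$ to itself, and integers $N_n\geq1$ such that:
\begin{enumerate}[(i)]
\item $d(x,f(x))\leq1$ for every vertex $x$;
\item $d(f(x),f(x'))\leq1$ whenever $x\sim x'$;
\item $f$ fixes every vertex of $Y_n$, and $f^{N_n}$ maps $V(X_n)$ into $V(Y_n)$.
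\end{enumerate}
\end{definition}

In this situation $f^{N_n}$ is a $1$-Lipschitz retraction, so $Y_n$ is isometrically embedded in $X_n$.

\begin{definition}[\cite{Win}]
Two graph sequences are \emph{approximately isomorphic} if their $n$-th terms have a common subgraph which contains a proportion $1-o(1)$ of the vertices and of the edges of both.
\end{definition}

\begin{restatable}{theorem}{universalthm}\label{thm-universal}
For every graph sequence $Y$ there is a graph sequence $X$ with geometric property (T) that deforms onto $Y$.
The inclusion induces isomorphisms
\[KX_*(Y)\cong KX_*(X),\quad K_*(\Cred(Y))\cong K_*(\Cred(X)),\quad K_*(\Cmax(Y))\cong K_*(\Cmax(X)),\]
which identify the assembly maps of $X$ with those of $Y$.
Moreover, $X$ can be chosen approximately isomorphic to a subsequence of $\Tel$.
\end{restatable}

So whatever the assembly maps do for some graph sequence, they also do for one with geometric property (T).
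In contrast to the stability theorem of \cite{Win}, both conjectures can be destroyed by small changes that keep geometric property (T) (Corollary \ref{cor-unstable}).

The graphs $\Tel_m$ are finite mapping telescopes of towers of Schreier graphs, ending in a point.
The layers shrink exponentially, so the top layer controls the spectral gap, while the whole graph slides down to the bottom layer.
For an ordinary expander this is enough.
For geometric property (T), the identifications made in the tower must also be visible locally in the top layer.
We arrange this by first dividing out the centre of a Kazhdan group, one finite subgroup at a time.

Several ingredients are known.
Section \ref{sec-K} is an instance of coarse homotopy invariance, which goes back to Higson and Roe \cite{HR}.
Kazhdan groups of block triangular matrices with a large centre appear in \cite{Cor}.
Infinite cones whose levels form a box space were studied by Sawicki \cite{Saw}.
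The closest earlier work we know is that of Kitsios, Schick and Vigolo \cite{KSV}.
There a swindle along the levels of an infinite warped cone kills the class of the natural ghost projection, although the conjecture still fails for those cones.

\section{The assembly maps under deformation}\label{sec-K}

In this section $X$ deforms onto $Y$, and $f$ and $N_n$ are as in Definition \ref{def-deform}.
We give $Y$ the metric induced from \eqref{eq-metric} and write $\iota$ for the inclusion.
Define $r\colon X\to Y$ by $r(x)=f^{N_n}(x)$ for $x\in X_n$.
The maps $f^k$ and $r$ are $1$-Lipschitz on the whole of $X$, since the distance between points of different graphs depends only on the two graphs.

\begin{lemma}\label{lem-homology}
The map $\iota_*\colon KX_*(Y)\to KX_*(X)$ is an isomorphism.
\end{lemma}
\begin{proof}
The map $r$ induces a proper simplicial map $P_R(X)\to P_R(Y)$, and $r\circ\iota$ is the identity.
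It therefore suffices to show that $\iota\circ r$ is properly homotopic to the inclusion as a map $P_R(X)\to P_{R+1}(X)$.

If $\sigma$ has diameter at most $R$, then $f^k(\sigma)\cup f^{k+1}(\sigma)$ has diameter at most $R+1$.
So $f^k$ and $f^{k+1}$ are linearly homotopic as maps $P_R(X)\to P_{R+1}(X)$.
For each $k\geq0$, run this homotopy during the time interval $[1-2^{-k},1-2^{-k-1}]$, and use $\iota\circ r$ at time $1$.
On every simplex the result is stationary near time $1$, so it is continuous.
A simplex moves only through simplices whose vertices lie in the graphs $X_n$ that it already meets, and each $X_n$ meets finitely many simplices of $P_R(X)$.
Hence the homotopy is proper.
\end{proof}

We give the corresponding argument for Roe algebras in full, because we need it for both completions.
It uses two standard facts about $*$-homomorphisms $\alpha,\beta\colon A\to B$ of $C^*$-algebras \cite[Section 2.7]{WY4}.
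\begin{enumerate}[(a)]
\item If $\alpha$ and $\beta$ have orthogonal ranges, then $(\alpha+\beta)_*=\alpha_*+\beta_*$ on $K$-theory.
\item If $w$ is a partial isometry in the multiplier algebra of $B$ and $w^*w\alpha(a)=\alpha(a)$ for all $a$, then $w\alpha(\cdot)w^*$ and $\alpha$ induce the same map on $K$-theory.
\end{enumerate}

\begin{lemma}\label{lem-roe}
Let $C^*$ stand for either $\Cred$ or $\Cmax$.
Then $\iota_*\colon K_*(C^*(Y))\to K_*(C^*(X))$ is an isomorphism.
\end{lemma}
\begin{proof}
The elements of $\mathbb C[X]$ supported on finitely many $X_n$ form an ideal $I_X$.
It is an increasing union of $C^*$-algebras, so in either completion its closure is the algebra $\mathcal K_X$ of compact operators on $L^2X\otimes H$.
Put $Q(X)=C^*(X)/\mathcal K_X$, and define $Q(Y)$ in the same way.
The inclusion $\mathcal K_Y\to\mathcal K_X$ is an isomorphism on $K$-theory.
By the five lemma, it is enough to prove the same for $\iota\colon Q(Y)\to Q(X)$.

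Modulo $I_X$, every element of $\mathbb C[X]$ is block diagonal, $T=(T_n)$, with $T_n$ compact on $L^2X_n\otimes H$.
Suppose we have, for each $n$, a $*$-homomorphism from the compact operators on $L^2X_n\otimes H$ to those on $L^2X_n\otimes H$ (or on $L^2Y_n\otimes H$) which does not increase propagation.
Together they define a $*$-homomorphism from $Q(X)$ to $Q(X)$ (or to $Q(Y)$).
In the maximal case this follows from the universal property.
In the reduced case it holds because the norm of $(T_n)$ in $Q(X)$ is $\limsup_n\norm{T_n}$.

Next, a block diagonal partial isometry $W$ of finite propagation is a multiplier of $C^*(X)$, and hence of $Q(X)$.
Indeed, for $T\in\mathbb C[X]$ the operators $WT$ and $T'=(1-W^*W)T$ lie in $\mathbb C[X]$, and $(WT)^*(WT)+T'^*T'=T^*T$.
So $\norm{WT}\leq\norm T$ in any $C^*$-norm, and similarly $\norm{TW}\leq\norm T$.

Choose isometries $U_{k,x}$ of $H$, for $k\geq0$ and $x\in X$, with mutually orthogonal ranges.
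For $0\leq k\leq N_n$, define an isometry $V_{n,k}$ of $L^2X_n\otimes H$ by
\[V_{n,k}(\delta_x\otimes v)=\delta_{f^k(x)}\otimes U_{k,x}v.\]
For different $k$ these have orthogonal ranges.
Since $f^k$ is $1$-Lipschitz, conjugation by $V_{n,k}$ does not increase propagation.
So we get four endomorphisms of $Q(X)$:
\begin{align*}
\alpha(T)_n&=V_{n,0}T_nV_{n,0}^*,&
\beta(T)_n&=\sum_{k=0}^{N_n-1}V_{n,k}T_nV_{n,k}^*,\\
\alpha'(T)_n&=V_{n,N_n}T_nV_{n,N_n}^*,&
\beta'(T)_n&=\sum_{k=1}^{N_n}V_{n,k}T_nV_{n,k}^*.
\end{align*}
We have $\alpha+\beta'=\beta+\alpha'$, and both sums are orthogonal.
The partial isometry $W$ with blocks $W_n=\sum_{k=0}^{N_n-1}V_{n,k+1}V_{n,k}^*$ has propagation at most $1$.
It satisfies $W^*W\beta(T)=\beta(T)$ and $W\beta(T)W^*=\beta'(T)$.
By (b) we get $\beta_*=\beta'_*$, and then (a) gives $\alpha'_*=\alpha_*$.
As $(V_{n,0})_n$ is an isometry of propagation $0$, (b) also shows that $\alpha_*$ is the identity.

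The range of $V_{n,N_n}$ lies in $L^2Y_n\otimes H$, so $\alpha'=\iota\circ\rho$ for a $*$-homomorphism $\rho\colon Q(X)\to Q(Y)$.
Thus $\iota_*\rho_*$ is the identity.
Since $f$ fixes $Y$, the map $\rho\circ\iota$ is conjugation by an isometry of propagation $0$.
So $\rho_*\iota_*$ is the identity too.
\end{proof}

\begin{corollary}\label{cor-points}
If $X$ deforms onto a sequence of one-vertex graphs, then $\mu$ and $\mu_{\max}$ are isomorphisms for $X$.
\end{corollary}
\begin{proof}
In this case $Y$ has asymptotic dimension $0$, so it has property A.
For a space of bounded geometry with property A, the map $\mu$ is an isomorphism \cite{Yu} and $\Cmax=\Cred$ \cite[Proposition 1.3]{SW}.
Now use Lemmas \ref{lem-homology} and \ref{lem-roe} and the naturality of the assembly maps.
\end{proof}

\section{Telescopes with geometric property (T)}\label{sec-T}

It remains to find graphs that have geometric property (T) and can nevertheless be deformed onto a given subgraph.
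We begin with the group.

Let $\Lambda$ be a group with a finite symmetric generating set $S$.
A \emph{tower} is a chain of equivariant maps
\[A_0\xrightarrow{q}A_1\xrightarrow{q}\cdots\xrightarrow{q}A_N\]
between finite transitive $\Lambda$-sets, such that $A_N$ is a point and all fibres of $q$ have at least two elements.
For $j>N$ we read $q^j\colon A_0\to A_j$ as the map to a point.

\begin{lemma}\label{lem-towers}
There are a finitely generated group $\Lambda$ with property (T) and, for each $m\geq1$, a tower $A^m_0\to\cdots\to A^m_{N(m)}$ with $N(m)\geq m$, such that:
\begin{enumerate}[(i)]
\item all fibres of $q$ have at most $21$ elements;
\item for every $j$ there is a number $\ell_j$, independent of $m$, such that any two points in the same fibre of $q^j\colon A^m_0\to A^m_j$ are related by an element of $\Lambda$ of word length at most $\ell_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
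Let $O=\mathbb F_2[t]$, and let $\Lambda\leq\SL_5(O)$ consist of the block matrices
\[\begin{pmatrix}1&u&z\\0&g&v\\0&0&1\end{pmatrix},\qquad g\in\SL_3(O),\quad u^{\mathsf T},v\in O^3,\quad z\in O.\]
Let $\Lambda_1$ be the subgroup with $v=0$, $z=0$, and $\Lambda_2$ the subgroup with $u=0$, $z=0$.
Both are isomorphic to $\SL_3(O)\ltimes O^3$.
This is a lattice in $\SL_3(k)\ltimes k^3$ for the local field $k=\mathbb F_2((t^{-1}))$, so it is finitely generated and has property (T) \cite[Corollary 1.4.16, Theorems 1.3.1 and 1.7.1]{BHV}.

The elementary matrices $e_{15}(z)$ are central in $\Lambda$, and $e_{15}(z)$ is the commutator of $e_{12}(z)\in\Lambda_1$ and $e_{25}(1)\in\Lambda_2$.
Every element of $\Lambda$ lies in $\Lambda_2\Lambda_1e_{15}(z)$ for some $z$, so it is a product of six elements of $\Lambda_1\cup\Lambda_2$.
In particular $\Lambda$ is finitely generated.
If a unitary representation of $\Lambda$ has almost invariant vectors, then some unit vector is moved by at most $1/7$ by all elements of $\Lambda_1\cup\Lambda_2$, and hence by at most $6/7$ by all elements of $\Lambda$.
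The point of least norm in the closed convex hull of its orbit is then non-zero and invariant.
So $\Lambda$ has property (T).

Let $G_m$ be the image of $\Lambda$ in $\SL_5(O/t^mO)$.
Reducing the middle block modulo $t$ maps $G_m$ onto $\SL_3(\mathbb F_2)$, which has order $8\cdot21$, and the kernel is a $2$-group.
So the Sylow $2$-subgroups of $G_m$ have index $21$.

The central subgroup $Z_j=\{e_{15}(z)\mid\deg z<j\}$ of $\Lambda$ has order $2^j$, and it injects into $G_m$ for $0\leq j\leq m$.
For these $j$, let $H_j$ be its image.
In a finite $2$-group, every proper subgroup has index two in a larger one.
So we can continue the chain $1=H_0<\cdots<H_m$ by steps of index two up to a Sylow $2$-subgroup, and then by one more step to $H_{N(m)}=G_m$.
Put $A^m_j=G_m/H_j$, with $\Lambda$ acting on the left.
This is a tower satisfying (i).

Now fix $j$.
For $m\geq j$ the fibres of $q^j$ are the orbits of the finite group $Z_j$, because $Z_j$ is central.
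There are only finitely many $m<j$, and for each of them $\Lambda$ acts transitively on the finite set $A^m_0$.
This gives (ii).
\end{proof}

We fix $\Lambda$, $S$ and these towers.
The \emph{telescope} $\Tel_m$ is the graph with vertex set $A^m_0\sqcup\cdots\sqcup A^m_{N(m)}$, in which $a$ is joined to $sa$ for $s\in S$, and to $q(a)$ if $a\notin A^m_{N(m)}$.
Here and below we discard loops and merge multiple edges.

More generally, we place a truncated telescope over each vertex of a given graph sequence $Y$.
Let $D\geq1$ bound the degrees in $Y$, and choose an integer $c$ with $2^c\geq4D$.
Pick a vertex $y_n$ of $Y_n$, write $|y|=d(y,y_n)$, and set
\[h(y_n)=0,\qquad h(y)=n+c|y|\quad\text{for }y\in V(Y_n)\setminus\{y_n\}.\]
Choose a strictly increasing sequence $m(n)\geq n+c\diam Y_n$.
When $n$ is understood we write $A_j=A^{m(n)}_j$, and we put $N_n=N(m(n))$.
Note that $h\leq N_n$ on $Y_n$.

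\begin{definition}\label{def-X}
The graph $X_n$ has as vertices the pairs $(y,a)$ with $y\in V(Y_n)$ and $a\in A_j$, where $h(y)\leq j\leq N_n$.
We call $j$ the \emph{depth} of $(y,a)$.
The edges are
\[(y,a)\sim(y,sa)\ \ (s\in S),\qquad (y,a)\sim(y,q(a)),\qquad (y,a)\sim(y',a)\ \ (y\sim y'),\]
whenever both ends are vertices.
\end{definition}

The degrees in $X$ are at most $|S|+22+D$.
The vertices of depth $N_n$ span a copy of $Y_n$, which we identify with $Y_n$.
Every vertex is joined to this copy by a path, so $X_n$ is connected.
The vertices over $y_n$ span a copy of $\Tel_{m(n)}$, and they include all vertices of depth $0$.
Since $|A_0|\geq2^{m(n)}$, we have $|V(X_n)|\to\infty$.
If every $Y_n$ is a point and $m(n)=n$, then $X=\Tel$.

The group $\Lambda$ acts on $X$ by $g(y,a)=(y,ga)$.
We write $(u_g\xi)(x)=\xi(g^{-1}x)$, so that $g\mapsto u_g$ is a homomorphism from $\Lambda$ to the unitaries of $\Ccs[X]$.
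From now on $\Delta=\Delta_X$, and we omit the name of a representation from the notation.
We need two lemmas.
The first is a variant of the description of constant vectors in \cite{WY3}.

\begin{lemma}\label{lem-rows}
Let $T\in\Ccs[X]$ be an operator all of whose rows sum to zero.
\begin{enumerate}[(i)]
\item Suppose there is $\ell$ such that any two vertices in the support of the same row of $T$ are related by an element of $\Lambda$ of length at most $\ell$.
Then, in every representation, $T$ vanishes on the $\Lambda$-invariant vectors.
\item There is a constant $M_T$ such that $\norm{T\xi}\leq M_T\langle\Delta\xi,\xi\rangle^{1/2}$ for every vector $\xi$ in every representation.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For each non-zero row $x$, choose a vertex $z_x$ in its support.
For each $z$ in that support, choose $g(x,z)\in\Lambda$ of length at most $\ell$ with $z=g(x,z)^{-1}z_x$.
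Let $T_g$ be the matrix whose $(x,z_x)$ entry is $T_{xz}$ if $g=g(x,z)$ for some $z$, and whose other entries vanish.
It has bounded entries and finite propagation.
For $\xi\in L^2X$ we have
\[(T\xi)(x)=\sum_zT_{xz}(\xi(z)-\xi(z_x))=\sum_{|g|\leq\ell}(T_g(u_g-1)\xi)(x).\]
So $T=\sum_{|g|\leq\ell}T_g(u_g-1)$ in $\Ccs[X]$, and the claim follows.

(ii) Split the edges of $X$ into finitely many matchings.
Let $\tau_i\in\Ccs[X]$ be the involution that exchanges the two ends of each edge in the $i$-th matching and fixes all other vertices.
Then $\Delta=\sum_i(1-\tau_i)$, and each summand is positive in every representation.
Hence
\[\norm{(\tau_i-1)\xi}^2=2\langle(1-\tau_i)\xi,\xi\rangle\leq2\langle\Delta\xi,\xi\rangle.\]
If $T$ has propagation $R$, any two vertices in the support of a row are related by a word of length at most $2R$ in the $\tau_i$.
The argument of (i) then writes $T$ as a finite sum of terms $T_w(w-1)$, where $T_w\in\Ccs[X]$ and $w$ is such a word.
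Finally, $\norm{(w-1)\xi}\leq2R\max_i\norm{(\tau_i-1)\xi}$.
\end{proof}

Next we define an operator that averages towards the top layer.
For $y\neq y_n$, choose a neighbour $y^+$ of $y$ with $|y^+|=|y|-1$.
Then $h(y)-c\geq h(y^+)$.
For a vertex $x=(y,a)$ of depth $j>0$, put
\[F(x)=\begin{cases}
\{(y,a')\mid a'\in A_{j-1},\ q(a')=a\}&\text{if }j>h(y),\\
\{(y^+,a')\mid a'\in A_{j-c},\ q^c(a')=a\}&\text{if }j=h(y).
\end{cases}\]
This is a set of vertices at distance at most $c+1$ from $x$.
Define $E\in\Ccs[X]$ by
\[(E\xi)(x)=\frac1{|F(x)|}\sum_{z\in F(x)}\xi(z)\]
if $x$ has positive depth, and by $(E\xi)(x)=0$ if $x$ has depth $0$.

\begin{lemma}\label{lem-E}
We have $\norm E_{\max}^2\leq3/4$.
\end{lemma}
\begin{proof}
Number the neighbours of each vertex of $Y$.
Give a vertex $x=(y,a)$ of depth $j>0$ type $0$ if $j>h(y)$.
Give it type $i\in\{1,\ldots,D\}$ if $j=h(y)$ and $y$ is the $i$-th neighbour of $y^+$.
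For distinct vertices of the same type, the sets $F(x)$ are disjoint.

Let $E_i$ be obtained from $E$ by keeping only the rows of type $i$.
By this disjointness, $E_iE_i^*$ is diagonal, with entry $1/|F(x)|$ at each vertex $x$ of type $i$ and $0$ elsewhere.
The diagonal operators form a $C^*$-algebra, so their maximal norm is the supremum norm.
We have $|F(x)|\geq2$ for type $0$ and $|F(x)|\geq2^c$ for the other types.
Thus $\norm{E_0}_{\max}^2\leq1/2$ and $\norm{E_i}_{\max}^2\leq2^{-c}$ for $i\geq1$.
Different types occupy different rows, so $E^*E=\sum_iE_i^*E_i$.
Therefore $\norm E_{\max}^2\leq1/2+D2^{-c}\leq3/4$.
\end{proof}

\begin{proposition}\label{prop-T}
The sequence $X$ of Definition \ref{def-X} has geometric property (T).
\end{proposition}
\begin{proof}
Fix a representation of $\Ccs[X]$, and let $P$ be the orthogonal projection onto the $\Lambda$-invariant vectors.
Write $\chi_j$, $\chi_{>j}$ and $\chi_{\geq j}$ for the diagonal projections onto the vertices of depth $j$, more than $j$, and at least $j$.
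By Lemma \ref{lem-E}, the operator $1-E$ is invertible, with inverse of norm at most $8$.
Put
\[K=(1-E)^{-1}\chi_0=\sum_{i\geq0}E^i\chi_0.\]
We will show that $KP\xi$ is close to $\xi$, and that it lies in the kernel of $\Delta$.

Since $\Lambda$ has property (T), there is a constant $\kappa$, independent of the representation, with $\norm{\xi-P\xi}\leq\kappa\sum_{s\in S}\norm{(u_s-1)\xi}$ for all $\xi$.
Moreover,
\[(1-E)(\xi-KP\xi)=(1-\chi_0-E)\xi+\chi_0(\xi-P\xi).\]
The operators $u_s-1$ and $1-\chi_0-E$ have zero row sums.
So Lemma \ref{lem-rows}(ii) gives a constant $M$, independent of the representation, such that
\begin{equation}\label{eq-close}
\norm{\xi-KP\xi}\leq M\langle\Delta\xi,\xi\rangle^{1/2}\quad\text{for all }\xi.
\end{equation}

To prove that $\Delta KP=0$, we first describe the matrices $E^i\chi_0$.
For a vertex $x=(y,a)$ of depth $j$ in $X_n$, let
\[B(x)=\{(y_n,a')\mid a'\in A_0,\ q^j(a')=a\}.\]
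Passing from a vertex $x$ to a vertex of $F(x)$ lowers the depth by $1$ or by $c$.
Repeating this, we arrive in $B(x)$ after a number of steps $i(x)$ which depends only on $y$ and $j$, and $j/c\leq i(x)\leq j$.
Row $x$ of $E^i\chi_0$ vanishes for $i\neq i(x)$.
For $i=i(x)$ it is a probability vector $k_x$ supported on $B(x)$.

Fix $j\geq0$.
An edge changes the depth by at most one, so $\chi_j\Delta E^i\chi_0=0$ for $i>j+1$.
Hence $\chi_j\Delta K$ is the image in our representation of
\[L_j=\sum_{i=0}^{j+1}\chi_j\Delta E^i\chi_0\in\Ccs[X].\]
The row of $L_j$ at a vertex $x=(y,a)$ of depth $j$ is $\sum_{x'\sim x}(k_x-k_{x'})$, and all other rows vanish.
So every row sums to zero.

We now locate the support of this row.
Let $B'$ be the fibre of $q^{j+1}$ in the top layer that contains $B(x)$.
If $x'=(y,sa)$, then $B(x')=sB(x)$.
If $x'=(y,q(a))$, then $B(x')=B'$.
If $x'=(y,a')$ with $q(a')=a$, or $x'=(y',a)$, then $B(x')\subseteq B(x)$.
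Thus the row is supported in $B'\cup\bigcup_{s\in S}sB'$.
By Lemma \ref{lem-towers}(ii), any two vertices of this set are related by an element of $\Lambda$ of length at most $\ell_{j+1}+2$.
This bound does not depend on $x$ or on $n$.
So Lemma \ref{lem-rows}(i) applies, and $\chi_j\Delta KP=L_jP=0$.

This holds for every $j$, so $\Delta KP=\chi_{>J}\Delta KP$ for every $J$.
We have $\chi_{>J}\Delta=\chi_{>J}\Delta\chi_{\geq J}$, and $\chi_{\geq J}E^i\chi_0=0$ for $i<J/c$.
Therefore
\[\norm{\Delta KP}\leq\norm\Delta_{\max}\sum_{i\geq J/c}\norm E_{\max}^i.\]
Letting $J\to\infty$ gives $\Delta KP=0$.

Finally, let $\xi$ be orthogonal to $\ker\Delta$.
Since $KP\xi\in\ker\Delta$, inequality \eqref{eq-close} gives
\[\norm\xi^2\leq\norm{\xi-KP\xi}^2\leq M^2\langle\Delta\xi,\xi\rangle.\]
So in every representation the spectrum of $\Delta$ lies in $\{0\}\cup[M^{-2},\infty)$.
\end{proof}

We can now prove both theorems.

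\universalthm*
\begin{proof}
Let $X$ be as in Definition \ref{def-X}.
It has geometric property (T) by Proposition \ref{prop-T}.
Define $f(y,a)=(y,q(a))$ on vertices of depth less than $N_n$, and let $f$ fix the vertices of depth $N_n$.
Conditions (i) and (iii) of Definition \ref{def-deform} are clear.
Since $q$ is equivariant, $f$ sends an edge of each of the three kinds to an edge of the same kind or to a single vertex, which gives (ii).
So $X$ deforms onto $Y$.
The statements about $K$-theory follow from Lemmas \ref{lem-homology} and \ref{lem-roe} and naturality.

For the last statement, note that $|A_j|\leq2^{-j}|A_0|$, and that at most $D^k$ vertices $y$ have $|y|=k$.
So the number of vertices of $X_n$ outside the copy of $\Tel_{m(n)}$ over $y_n$ is at most
\[\sum_{k\geq1}D^k\,2^{1-n-ck}|A_0|\leq2^{-n}|A_0|.\]
The degrees are bounded, and $\Tel_{m(n)}$ has at least $|A_0|$ vertices and at least $|A_0|$ edges.
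Hence $X$ is approximately isomorphic to $(\Tel_{m(n)})$.
\end{proof}

\mainthm*
\begin{proof}
Take each $Y_n$ to be a point and $m(n)=n$, so that $X=\Tel$.
By the preceding proof, $\Tel$ has geometric property (T) and deforms onto $Y$.
Now apply Corollary \ref{cor-points}.
\end{proof}

\begin{remark}
Lemma \ref{lem-towers}(ii) was used only to prove that $\Delta KP=0$.
In the standard representation on $L^2X$ this is automatic, because $P\xi$ is constant on each top layer and the rows of $K$ are probability vectors.
So if we only want an expander satisfying both conjectures, there are simpler examples.
One is the sequence of graphs on $(\mathbb Z/2^n\mathbb Z)^3$ in which $v$ is joined to $2v$ and to $e_{ij}(\pm1)v$ for $i\neq j$.
These are the telescopes of the towers for $\SL_3(\mathbb Z)$ in which $A_j$ is the set of vectors of order $2^{n-j}$ and $q$ is doubling.
\end{remark}

\begin{remark}
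We can see directly why the usual obstruction disappears.
Any closed walk in $\Tel_m$ differs from its image under $f$ by the closed walks $(x,x',f(x'),f(x))$, one for each of its edges $(x,x')$.
So the fundamental group of $\Tel_m$ is normally generated by cycles of length at most $4$.
In the notation of \cite{Win}, we have $Z_4(\Tel_m)=Z(\Tel_m)$.
In particular, $\Tel_m$ has no non-trivial connected cover that is isometric on large balls.
The homomorphism $\alpha'$ from the proof of Lemma \ref{lem-roe} sends the Kazhdan projection to a rank one projection at the bottom vertex of each $\Tel_m$.
So in $K_0(Q(\Tel))$ the Kazhdan projection has the same class as a sequence of points.
\end{remark}

Every subsequence of $\Tel$ deforms onto a sequence of points, so it satisfies both conjectures.
We finish by showing that a small change can destroy one or both of them.

\begin{corollary}\label{cor-unstable}
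There are graph sequences $X$ and $X'$ with geometric property (T), each approximately isomorphic to a subsequence of $\Tel$, with the following properties.
For $X$, the map $\mu_{\max}$ is an isomorphism but $\mu$ is not surjective.
For $X'$, neither map is surjective.
\end{corollary}
\begin{proof}
For an expander whose girth tends to infinity, $\mu$ is not surjective \cite{WY1} and $\mu_{\max}$ is an isomorphism \cite{WY2}.
Applying Theorem \ref{thm-universal} to such an expander gives $X$.

Now let $Y$ be the sequence of Cayley graphs of $\SL_3(\mathbb Z/2^n\mathbb Z)$ with respect to the elementary matrices $e_{ij}(\pm1)$.
The class of its Kazhdan projection is not in the image of $\mu$ \cite{Hig,WY1}.
Since $Y$ has geometric property (T) \cite{WY3}, this projection lifts to a projection in $\Cmax(Y)$, whose class then cannot be in the image of $\mu_{\max}$.
Applying Theorem \ref{thm-universal} to $Y$ gives $X'$.
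\end{proof}

Our examples are far from homogeneous.
We do not know whether an expander consisting of Cayley graphs can satisfy the coarse Baum--Connes conjecture.

\end{document}
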